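\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\1{\mathbf{1}}
\def\E{\mathbf{E}}
\def\Prob{\mathbf{P}}
\def\Var{\mathrm{Var}}
\def\cC{\mathcal{C}}
\def\cX{\mathcal{X}}
\def\cE{\mathcal{E}}
\def\HN{\mathcal{H}_N}
\def\XN{\vec{X}_N}
\def\PN{\mathbb{P}_{N,\beta}}
\def\ZN{Z_{N,\beta}}
\def\bP{\overline{P}}
\def\bM{\overline{\mathcal{M}}}
\def\Emp{\overline{\mathrm{Emp}}_N}
\def\W{\mathbb{W}_s}
\def\bW{\overline{\mathbb{W}}_s}
\def\bS{\overline{\mathsf{S}}}
\def\bF{\overline{\mathcal{F}}_\beta}
\def\Ent{\mathrm{Ent}}
\def\ent{\mathsf{ent}}
\def\Poi{\mathbf{\Pi}}
\def\Dil{\mathrm{Dil}}
\def\osc{\mathrm{osc}}
\def\err{\mathsf{err}}
\def\eps{\varepsilon}

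\title{Large Deviation Principles for Riesz Gases with an Arbitrary Positive Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ particles in $\R^d$ with pair interaction $|x-y|^{-s}$ in an external field. For every $d\ge1$ and every $s>0$ we prove a large deviation principle at speed $N$ for the tagged empirical process. Such a principle was known for $s>d$ (Hardin, Lebl\'e, Saff and Serfaty) and for $d-2\le s<d$ (Lebl\'e and Serfaty). We add the sub-Coulomb range $0<s<d-2$ and the critical exponent $s=d$, and we remove the smoothness assumptions in the known ranges. For $s>d$, the confinement set and the non-negative external field need only be measurable. The energy in the rate function is an explicit integral of the fluctuations of the number of points in balls. We also obtain the order $N$ term of the free energy and, for $s\le d$, the next-order term of the minimal energy.
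\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Riesz gases}
Fix $d\ge1$ and $s>0$, and put $g(x):=|x|^{-s}$. Given a set $\Omega\subset\R^d$ and an external field $V$, the energy of $\XN=(x_1,\dots,x_N)\in\Omega^N$ is
\begin{equation}\label{HN}
\HN(\XN):=\sum_{i\ne j}g(x_i-x_j)+\tau_N\sum_{i=1}^NV(x_i),\qquad
\tau_N:=\begin{cases}N&\text{if }s<d,\\ N\log N&\text{if }s=d,\\ N^{s/d}&\text{if }s>d.\end{cases}
\end{equation}
The factor $\tau_N$ makes the two sums comparable. For $\beta>0$ we study the probability measure
\begin{equation}\label{Gibbs}
d\PN(\XN):=\frac1{\ZN}\exp\big(-\beta N^{-s/d}\HN(\XN)\big)\1_{\Omega^N}(\XN)\,d\XN .
\end{equation}
At this temperature, energy and entropy compete at the scale $N^{-1/d}$.

For $s>d$, Hardin, Lebl\'e, Saff and Serfaty \cite{HLSS} proved a large deviation principle (LDP) for the tagged empirical process, which records the local arrangements of the particles at that scale. They assume that $\Omega$ is closed with $C^1$ boundary and that $V$ is continuous and confining. They ask whether $|\partial\Omega|=0$ would be enough, and they expect the assumption of continuity to be sharp. Translation-invariant systems with short-range interactions had been treated earlier by Georgii \cite{Geo}.

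For $d-2\le s<d$, and for the logarithmic kernel in dimensions one and two, the LDP is due to Lebl\'e and Serfaty \cite{LS}. There the equilibrium measure must have a H\"older density on a support with regular boundary. The proof writes the energy in terms of an electric field, which is then screened. It requires $g$ to be the Green function of a second-order operator, possibly after adding a dimension, and this is the source of the restriction on $s$. Avoiding this representation is stated as an open problem in \cite[Section 1.1]{HLSS}. Later refinements to smaller scales and varying temperatures \cite{AS,Ser} also rely on it. The LDP of Padilla-Garza \cite{PG} allows general kernels, but in a high-temperature regime where the energy enters through its mean-field part. See \cite{Lew} for a survey.

At zero temperature, the next-order term of the energy in an external field was found in \cite{PS} for $d-2\le s<d$. It is known for all $0<s<d$ on flat tori \cite{HSSS} and for a related optimal transport problem \cite{CP}. For $s=d$ and $V=0$ the leading term is given in \cite{HS}, and the next term on spheres is the subject of a conjecture in \cite{BHS}.

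In this paper we prove the LDP for all $s>0$, by one argument which uses neither electric fields nor screening. To our knowledge the cases $0<s<d-2$ and $s=d$ are new. For $s>d$ we show that no regularity of $\Omega$ or $V$ is needed. We do not treat the logarithmic kernel, nor sets $\Omega$ of lower dimension.

\subsection{Assumptions and notation}\label{sec:ass}
We write $B(x,r)$ for open balls, $B_r:=B(0,r)$, and $K_R:=(-R/2,R/2)^d$. Absolutely continuous measures are identified with their densities.

\subsubsection{Assumptions}
Throughout, $\Omega$ is a Borel set of positive measure, $V:\Omega\to[0,\infty)$ is a Borel function, and
\begin{equation}\label{A0}
\int_\Omega e^{-\beta_0V}<\infty\quad\text{for some }\beta_0>0 .
\end{equation}

\emph{If $s>d$}, we only ask that \eqref{A0} hold with $\beta_0=\beta$. This is equivalent to $\ZN<\infty$: it is sufficient because $g\ge0$, and necessity is seen by integrating one particle far away from the others. In this case we set $\mu:=0$ and $\zeta:=0$.

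\emph{If $s<d$}, we ask for a probability density $\mu$ vanishing outside $\Omega$ and a constant $c_V$ such that
\begin{gather}
\mu\in L^q(\R^d)\ \text{ for some }q>\frac d{d-s},\label{A1}\\
\zeta:=2g*\mu+V-c_V\ \text{ is non-negative on $\Omega$ and vanishes $\mu$-a.e.}\label{A2}
\end{gather}
Here \eqref{A2} is the Euler--Lagrange condition of the equilibrium measure. (Removing a null set from $\Omega$ does not change $\PN$.) By \eqref{A1}, $g*\mu$ is bounded. We set $I_V:=\int(g*\mu+V)\mu$.

Every bounded density $\mu$ with compact support occurs: take $\Omega=\R^d$ and $V=2\|g*\mu\|_\infty-2g*\mu+\mathrm{dist}(\cdot,\mathrm{supp}\,\mu)$. For $V=|x|^2$ and $s>d-4$, the density $\mu$ is a multiple of $(R^2-|x|^2)_+^{(s-d+2)/2}$, see \cite{FM}. Hence the harmonic potential is covered for all $0<s<d$ when $d\le4$.

\emph{If $s=d$}, we define
\[
\mu:=\frac{(c_V-V)_+}{2|B_1|}\1_\Omega,\qquad \zeta:=2|B_1|\mu+V-c_V=(V-c_V)_+\ \text{ on }\Omega,\qquad I_V:=\int(|B_1|\mu+V)\mu ,
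\]
where $c_V$ is determined by $\int\mu=1$. It exists because the sublevel sets of $V$ have finite measure. Note that $\mu$ is bounded. Let $\osc(x,t)$ be the oscillation of $\mu$ on $B(x,t)$. We assume the Dini condition
\begin{equation}\label{A3}
\mathsf D\in L^2(\R^d),\qquad\text{where }\ \mathsf D(x):=\int_0^2\osc(x,t)\,\frac{dt}t .
\end{equation}
Jumps are allowed. For instance, if $\Omega$ is a bounded Lipschitz domain and $V$ is H\"older continuous, then $\mathsf D$ has compact support and is at most $C(1+|\log\mathrm{dist}(\cdot,\partial\Omega)|)$. The condition also holds if $\Omega=\R^d$ and $V$ is locally H\"older continuous and tends to infinity.

\subsubsection{Empirical processes}
A prime denotes passage to the microscopic scale:
\[
\XN':=\sum_{i=1}^N\delta_{N^{1/d}x_i},\qquad A':=N^{1/d}A\ \text{ for a set }A,\qquad \rho'(y):=\rho(N^{-1/d}y)\ \text{ for a function }\rho .
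\]
Let $\theta_y$ be the translation by $-y$. As in \cite{LS,HLSS}, the \emph{tagged empirical process} is
\[
\Emp(\XN):=\int_{\R^d}\delta_{(x,\,\theta_{N^{1/d}x}\XN')}\,dx .
\]
It lies in a compact metric space $\bM$ defined in Section \ref{sec:config}. We let the tag $x$ range over $\R^d$. Restricting the tags to $\Omega$, or to the support of $\mu$, is a continuous map, so the versions used in \cite{HLSS,LS} follow by contraction.

\subsection{Main results}

\subsubsection{Large deviations of the empirical processes}
The free energy $\bF$ is defined in Section \ref{sec:rate}, from an energy $\W(P)$ and a specific entropy $\ent(P)$ of stationary point processes $P$. When $s<d$, for example,
\[
\W(P)=c_{s,d}\int_0^\infty\big(\Var_P[n_r]-\E_P[n_r]\big)\frac{dr}{r^{d+s+1}},
\]
where $n_r$ is the number of points in $B_r$.

\begin{theo}\label{thm}
Let $d\ge1$, $s>0$ and $\beta>0$. Under the assumptions of Section \ref{sec:ass}, the laws of $\Emp$ under $\PN$ satisfy a large deviation principle on $\bM$, at speed $N$, with good rate function $\bF-\min\bF$.
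\end{theo}

For $s>d$, $\bF$ is the functional of \cite{HLSS}. Thus \cite[Theorem 1.1]{HLSS} holds for every Borel set $\Omega$ and every Borel $V\ge0$ for which the Gibbs measure exists.

Define, with infima over stationary $P$ of intensity one,
\[
\mathsf f(t):=\inf_P\big(t\,\W(P)+\ent(P)\big)\quad(t>0),\qquad C_{s,d}:=\inf_P\W(P).
\]
These numbers are finite and do not depend on $\Omega$ or $V$. For $s=d$, with the dimensional constant $c_0$ of \eqref{c0}, put
\begin{equation}\label{h}
h(x):=c_0\mu(x)+\int_{\R^d}\frac{\mu(x+z)-\1_{|z|<1}\,\mu(x)}{|z|^d}\,dz,\qquad J_V:=\int\big(h\mu+|B_1|\mu^2\log\mu\big).
\end{equation}

\begin{coro}\label{cor}
Up to an error $o(N)$, $\log\ZN$ equals
\begin{align*}
&-\beta I_VN^{2-s/d}-N\int\mu\,\big(\mathsf f(\beta\mu^{s/d})+\log\mu\big)&&\text{if }s<d,\\
&-\beta I_VN\log N-\beta J_VN-N\int\mu\,\big(\mathsf f(\beta\mu)+\log\mu\big)&&\text{if }s=d,\\
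&-N\inf_\rho\int_\Omega\rho\,\big(\mathsf f(\beta\rho^{s/d})+\log\rho+\beta V\big)&&\text{if }s>d,
\end{align*}
where $\rho$ ranges over the probability densities on $\Omega$.
\end{coro}

\subsubsection{The case of minimizers}
\begin{prop}\label{prop:min}
Let $0<s\le d$. Then
\[
\inf_{\Omega^N}\HN=\begin{cases}I_VN^2+\big(C_{s,d}\int\mu^{1+s/d}+o(1)\big)N^{1+s/d}&\text{if }s<d,\\[3pt]
I_VN^2\log N+\big(J_V+C_{d,d}\int\mu^2+o(1)\big)N^2&\text{if }s=d.\end{cases}
\]
If $\HN(\XN)\le\inf\HN+o(N^{1+s/d})$, then every limit point $dx\otimes P^x$ of $\Emp(\XN)$ is such that, for a.e.\ $x$, $P^x$ minimizes $\W$ among stationary processes of intensity $\mu(x)$.
\end{prop}

\subsection{Outline of the method}
We prove that energy plus entropy $\Gamma$-converges as a functional of the law of the particles, and deduce the LDP. This is a standard route, see \cite{DE,Mar}.

We write $g$ as a superposition of overlap functions of balls, following Fefferman and de la Llave \cite{FL} (see also \cite{HaSe}). The energy becomes an integral over scales of local squared discrepancies. Its lower bound then follows from Fatou's lemma.

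The main task is to build random configurations that look like a given process and have the right energy and entropy. We paste independent samples of the process in large microscopic regions, and we thin them at random so that the \emph{expected} density is exactly proportional to $\mu'$. Different regions then have no long-range interaction on average, although none of them is neutral. The same cancellation underlies the subadditivity of the uniform electron gas \cite{LLS,CP}; see \cite{Cs} for recent work on that model. Thinning does not increase relative entropy and needs no smoothness. We produce slightly too many points and delete the excess at random, which creates no close pairs.

It remains to show that cutting a process off at the boundary of a large region costs little energy. For cubes this leads to the intrinsic energy of Lebl\'e \cite{Leb}, which is compared there with the electric energy by screening. We use balls, packed as in the ``Swiss cheese'' of Lieb and Lebowitz \cite{LL}, a device also used in \cite{CP}. Lemma \ref{lem:ball} shows that the cost is then negligible for every process of finite energy and every $s>0$. Its proof uses the spectral measure, whose link with the planar Coulomb energy appears in \cite{HL}.

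\section{General definitions}

\subsection{(Random) (tagged) point configurations}\label{sec:config}
Let $\cX$ be the Polish space of locally finite counting measures on $\R^d$, with the vague topology. For $\cC\in\cX$ we write $\cC(\varphi):=\int\varphi\,d\cC$, $n_r(\cC):=\cC(B_r)$ and $|\cC|:=\cC(\R^d)$. Sums over pairs of distinct points are taken with multiplicity. The Poisson process of intensity $a$ (a constant or a function) is $\Poi^a$. If $P$ is a stationary law on $\cX$ of intensity $m$, its image $\Dil_aP$ under $y\mapsto a^{-1/d}y$ has intensity $am$. We let $\Dil_0P$ be the empty process.

Let $\bM$ be the set of measures $\bP=dx\otimes P^x$ on $\R^d\times\cX$, where the $P^x$ are probability measures and
\[
\int\E_{P^x}[n_r]\,dx\le|B_r|\quad\text{for all }r>0 .
\]
Equality holds for $\Emp(\XN)$. We give $\bM$ the topology of weak convergence of the finite measures $e^{-|x|^2}\bP$. The constraint implies tightness, and it is closed because $n_r$ is lower semi-continuous. So $\bM$ is compact. Convergence in $\bM$ is equivalent to weak-$*$ convergence in $L^\infty$ of $x\mapsto\E_{P^x}[F]$ for every $F\in C_b(\cX)$.

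Choose a sequence of functionals separating the points of $\bM$, of the form
\[
T_l(\bP)=\int\chi_l(x)\,\E_{P^x}[F_l]\,dx,\qquad F_l(\cC)=e^{-\cC(\varphi_l)},
\]
with $\chi_l,\varphi_l\in C_c(\R^d)$ non-negative and $\int\chi_l\le1$. By compactness, the distance $d_{\bM}(\bP_1,\bP_2):=\sum_l2^{-l}|T_l(\bP_1)-T_l(\bP_2)|$ induces the topology. Its balls $B(\bP,\eps)$ are convex.

\subsection{Specific relative entropy}
We use the following standard properties of the relative entropy $\Ent$ of two probability measures, see \cite{DE}. It is jointly convex and jointly lower semi-continuous for weak convergence. It is additive over products, and superadditive when the second measure is a product. It does not increase when the same Markov kernel is applied to both measures (\emph{data processing}). For any event $A$,
\begin{align}
\Ent(Q|\tilde Q)&\ge Q(A)\,\Ent\big(Q(\cdot|A)\,\big|\,\tilde Q(\cdot|A)\big),\label{E1}\\
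\Ent(Q|\tilde Q)&\ge-Q(A)\log\tilde Q(A)-\log2 .\label{E2}
\end{align}

Let $P$ be stationary with intensity $m<\infty$. Denoting restrictions by subscripts, superadditivity gives (see \cite{GZ})
\begin{equation}\label{ent}
\ent[P|\Poi^a]:=\lim_{R\to\infty}R^{-d}\Ent(P_{K_R}|\Poi^a_{K_R})=\sup_{R>0}R^{-d}\Ent(P_{K_R}|\Poi^a_{K_R}).
\end{equation}
We set $\ent(P):=\ent[P|\Poi^m]$. The explicit density of $\Poi^m_{K_R}$ with respect to $\Poi^a_{K_R}$, and a change of scale, give
\begin{equation}\label{entscale}
\ent[P|\Poi^a]=\ent(P)+m\log\frac ma-m+a,\qquad\ent(\Dil_aP)=a\,\ent(P).
\end{equation}

\subsection{Riesz energy of stationary processes}
Let $\phi_r(v):=|B_r\cap(B_r+v)|$. By homogeneity, and because $s>0$, there is $c_{s,d}>0$ such that
\begin{equation}\label{FdL}
g=\int_0^\infty\phi_r\,\omega(dr),\qquad\omega(dr):=c_{s,d}\,r^{-d-s-1}dr .
\end{equation}
We set $r_0:=0$ if $s<d$, $r_0:=1$ if $s=d$, and $r_0:=\infty$ if $s>d$. The background $\mu$ will interact through the kernel
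\[
w:=\int_{r>r_0}\phi_r\,\omega(dr).
\]
Thus $w=g$ if $s<d$ and $w=0$ if $s>d$. If $s=d$, then $c_{d,d}=d/|B_1|$ (use $\int\phi_1=|B_1|^2$), and $w$ is bounded and equal to $g$ outside $B_2$. In that case we put
\begin{equation}\label{c0}
c_0:=\int_{B_2}w-d|B_1|\log2 .
\end{equation}

For $P$ stationary with intensity $m<\infty$, define
\begin{equation}\label{W}
\W(P):=\int_0^\infty\Big(\E_P[n_r(n_r-1)]-\1_{r>r_0}\,m^2|B_r|^2\Big)\,\omega(dr).
\end{equation}
For $r>r_0$ the integrand equals $\Var_P[n_r]-\E_P[n_r]$. Its negative part is therefore at most $\1_{r>r_0}\min(m|B_r|,m^2|B_r|^2)$, and
\begin{equation}\label{neg}
\int_{r>r_0}\min(m|B_r|,m^2|B_r|^2)\,\omega(dr)\le\begin{cases}Cm^{1+s/d}&\text{if }s<d,\\ Cm&\text{if }s\ge d.\end{cases}
\end{equation}
So $\W(P)\in(-\infty,\infty]$. A change of variable in $r$ gives
\begin{equation}\label{Wscale}
\W(\Dil_aP)=a^{1+s/d}\,\W(P)+\1_{s=d}\,|B_1|(am)^2\log a .
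\end{equation}

Let $\alpha$ be the reduced second factorial moment measure of $P$, defined by
\[
\E_P\sum_{y\ne z\in\cC}\varphi(y,z)=\iint\varphi(y,y+v)\,dy\,\alpha(dv)\qquad(\varphi\ge0).
\]
Then $\E_P[n_r(n_r-1)]=\int\phi_r\,d\alpha$. For $s>d$, monotone convergence gives
\[
\W(P)=\int g\,d\alpha=\lim_{R\to\infty}R^{-d}\,\E_P\sum_{y\ne z\in\cC\cap K_R}g(y-z),
\]
which is the energy of \cite{HLSS}.

\subsection{The rate function}\label{sec:rate}
Let
\[
\lambda:=e^{-\beta V}\1_\Omega\ \text{ if }s>d,\qquad\lambda:=e^{-\beta_0\zeta}\1_\Omega\ \text{ if }s\le d .
\]
This function is integrable by \eqref{A0}, since $\zeta\ge V-c_V$ in the second case.

We call $\bP\in\bM$ \emph{admissible} if $P^x$ is stationary for a.e.\ $x$, its intensity $\rho(x)$ satisfies $\int\rho=1$, and, when $s\le d$, $\rho=\mu$ a.e. For admissible $\bP$ we set
\[
\bW(\bP):=\int\W(P^x)\,dx,\qquad\bS(\bP):=\int\ent(P^x)\,dx+\int\rho\log\frac\rho\lambda,\qquad\bF:=\beta\,\bW+\bS .
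\]
Otherwise $\bF(\bP):=+\infty$. Both $\bW$ and $\bS$ are bounded below, by \eqref{neg} and Jensen's inequality; note that $1+s/d<q$ when $s<d$.

For $s\le d$, the last term of $\bS$ is the finite constant $\int\mu\log\mu$. For $s>d$, finiteness of $\bF$ forces $P^x$ to be the empty process for a.e.\ $x\notin\Omega$, and then by \eqref{entscale}
\[
\bF(\bP)=\int_\Omega\Big(\beta\,\W(P^x)+\beta V(x)\rho(x)+\ent[P^x|\Poi^1]-1\Big)dx+1 ,
\]
as in \cite{HLSS}.

We shall need Mat\'ern's classical hard-core process.

\begin{lem}\label{lem:hc}
For each $m_0>0$ there is $r_*>0$ with the following property. For every Borel $f:\R^d\to[0,m_0]$ there is a point process of intensity $f$ whose correlation functions satisfy $\rho^{(k)}\le2^kf^{\otimes k}$ and
\[
\rho^{(2)}(y,z)=0\ \text{ if }|y-z|<r_*,\qquad\rho^{(2)}(y,z)=f(y)f(z)\ \text{ if }|y-z|>2r_* .
\]
Its entropy relative to $\Poi^f$ is at most $2\int f$.
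\end{lem}
\begin{proof}
Define $r_*$ by $e^{-2m_0|B_{r_*}|}=1/2$. From a sample of $\Poi^{2m_0}$, delete all points having a neighbor at distance less than $r_*$. Keep each remaining point $y$ with probability $f(y)/m_0$. If $y_1,\dots,y_k$ are $r_*$-separated, then
\[
\rho^{(k)}(y_1,\dots,y_k)=2^k\exp\Big(-2m_0\Big|\bigcup_iB(y_i,r_*)\Big|\Big)\prod_if(y_i),
\]
and otherwise $\rho^{(k)}$ vanishes. This gives the claims on correlations. Let $\int f<\infty$. Janossy densities are bounded by correlation functions, so the density with respect to $\Poi^f$ is at most $2^{|\cC|}e^{\int f}$. The entropy is thus at most $(1+\log2)\int f$.
\end{proof}

With $f=m_0=1$ we get a stationary process $P_*$ of intensity one, with $\ent(P_*)\le2$ and $\W(P_*)<\infty$. Hence $\mathsf f$ and $C_{s,d}$ are finite. Moreover $\bF\not\equiv+\infty$. Indeed, take $P^x=\Dil_{\rho(x)}P_*$, where $\rho=\mu$ if $s\le d$, and where $\rho$ is uniform on a bounded subset of $\Omega$ on which $V$ is bounded if $s>d$.

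\section{Preliminaries on the energy}
From now on $N$ is large. Constants $c,C>0$ may depend on $d,s,\beta,\Omega,V$.

\subsection{General properties}

\subsubsection{Finite configurations}
For a finite configuration $\cC$ and a non-negative multiple $\nu$ of $\mu'$, let
\[
\cE(\cC,\nu):=\sum_{y\ne z\in\cC}g(y-z)-2\,\cC(w*\nu)+\int(w*\nu)\,\nu .
\]
The last two terms are finite because $w*\nu$ is bounded. Put
\[
D_r(\cC,\nu):=\int_{\R^d}\Big[\big(\cC(B(y,r))-\1_{r>r_0}\,\nu(B(y,r))\big)^2-\cC(B(y,r))\Big]dy .
\]
Expanding the square and using \eqref{FdL} gives
\begin{equation}\label{scales}
\cE(\cC,\nu)=\int_0^\infty D_r(\cC,\nu)\,\omega(dr).
\end{equation}

\begin{lem}\label{lem:stab}
There is a non-negative $\ell\in L^1(\omega)$ such that $D_r(\cC,\sigma\mu')\ge-(N+|\cC|)\,\ell(r)$ for all $N$, $\cC$, $r$ and $\sigma\in[0,2]$. In particular $\cE(\cC,\sigma\mu')\ge-C(N+|\cC|)$.
\end{lem}
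\begin{proof}
For $r\le r_0$ we have $D_r\ge0$. For $r\ge1$ we use $D_r\ge-|\cC||B_r|$, which is integrable at infinity since $s>0$. There remains the case $s<d$, $r<1$. For an integer $n\ge1$ and a real $a$,
\[
(n-a)^2-n+2a=(n-1-a)^2+n-1\ge0 .
\]
Hence $(n-a)^2-n\ge-2a\1_{n\ge1}$ for all integers $n\ge0$. The set of $y$ such that $\cC(B(y,r))\ge1$ has measure at most $|\cC||B_r|$. By the inequalities of H\"older and Young,
\[
D_r\ge-4\|\mu\|_q\,N^{1/q}|\cC|^{1-1/q}\,|B_r|^{2-1/q}.
\]
The function $|B_r|^{2-1/q}$ is $\omega$-integrable at $0$ by \eqref{A1}.
\end{proof}

\subsubsection{The background potential when $s=d$}
\begin{lem}\label{lem:h}
Let $s=d$ and $h_N(x):=w*\mu'(N^{1/d}x)-|B_1|\mu(x)\log N$. Then $\|w*\mu'\|_\infty\le C\log N$, the function $h$ of \eqref{h} is in $L^2$, and
\[
e_N(x):=\sup_{|\tilde x-x|<N^{-1/d}}|h_N(\tilde x)-h(x)|
\]
tends to $0$ in $L^2(\R^d)$.
\end{lem}
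\begin{proof}
Let $\eta:=N^{-1/d}\le1/3$ and $w_N(z):=Nw(z/\eta)$. Then $w*\mu'(N^{1/d}\cdot)=w_N*\mu$. We have $w_N=g$ outside $B_{2\eta}$, $\int_{B_{2\eta}}w_N=C$ and $\int_{B_1}w_N=c_0+|B_1|\log N$. This gives the first claim, and
\[
h_N(\tilde x)=c_0\mu(\tilde x)+\int_{B_1}w_N(z)\big(\mu(\tilde x+z)-\mu(\tilde x)\big)dz+\int_{|z|\ge1}\frac{\mu(\tilde x+z)}{|z|^d}\,dz .
\]
Let $|\tilde x-x|<\eta$. The first term is bounded by $C(\mu(x)+\mathsf D(x))$. In the second, the region $|z|<2\eta$ contributes at most $C\osc(x,3\eta)\le C\mathsf D(x)$. Elsewhere the integrand is bounded by $|z|^{-d}\osc(x,2|z|)$, whose integral over $B_1$ is $d|B_1|\mathsf D(x)$. The third term is a convolution of two $L^2$ functions, so it is continuous in $\tilde x$. It is bounded by $C\big(\mu*(1+|\cdot|)^{-d}\big)(x)$, which is in $L^2$. Thus $h$ and all the $e_N$ are dominated by one function of $L^2$.

The function $\mu$ is continuous wherever $\mathsf D<\infty$, hence almost everywhere. If $\mathsf D(x)<\infty$ and $|\tilde x_N-x|<N^{-1/d}$, the bounds above and dominated convergence in $z$ give $h_N(\tilde x_N)\to h(x)$. So $e_N\to0$ a.e., and then in $L^2$.
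\end{proof}

\subsubsection{Splitting of the Hamiltonian}
Set $\Lambda_N:=I_VN^{2-s/d}$ if $s<d$, $\Lambda_N:=I_VN\log N+N\int h_N\mu$ if $s=d$, and $\Lambda_N:=0$ if $s>d$. On $\Omega^N$ define
\begin{equation}\label{GN}
G_N(\XN):=\cE(\XN',\mu')+\Big(\tau_NN^{-s/d}-\frac{\beta_0}\beta\Big)\sum_i\zeta(x_i)+\Delta_N(\XN),
\end{equation}
where $\Delta_N:=2\sum_ih_N(x_i)-2N\int h_N\mu$ if $s=d$, and $\Delta_N:=0$ otherwise. The middle term is non-negative for large $N$. When $s<d$ we have $w*\mu'(N^{1/d}x)=N^{1-s/d}g*\mu(x)$. Inserting this, or the definition of $h_N$, into $\cE$ and using $\int\zeta\mu=0$, we find
\begin{equation}\label{split}
N^{-s/d}\HN=\Lambda_N+G_N+\frac{\beta_0}\beta\sum_i\zeta(x_i)\qquad(s\le d).
\end{equation}
Consequently, for every $s>0$,
\begin{equation}\label{LN}
\ZN\,\PN=e^{-\beta\Lambda_N}\,\mathbb L_N,\qquad\text{where }\ \mathbb L_N:=e^{-\beta G_N}\lambda^{\otimes N}.
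\end{equation}

Consider the probability density $\xi_N(x):=\XN'\big(B(N^{1/d}x,\tfrac12)\big)/|B_{1/2}|$. If $s=d$, Fubini's theorem gives
\begin{equation}\label{linear}
\Big|\frac1N\sum_ih_N(x_i)-\int h\,\xi_N\Big|\le\int e_N\,\xi_N\le\|e_N\|_2\|\xi_N\|_2 .
\end{equation}
If $s\ge d$ and $\frac12\le r\le1$, then $D_r\ge D_{1/2}=N(|B_{1/2}|^2\|\xi_N\|_2^2-|B_{1/2}|)$. Combining this with Lemma \ref{lem:stab} and \eqref{linear}, we get
\begin{equation}\label{coer}
G_N\ge-CN\ \text{ for all }s,\qquad G_N\ge N\big(c\|\xi_N\|_2^2-C\big)\ \text{ for }s\ge d .
\end{equation}

\subsubsection{Energy of a stationary process in a large ball}
\begin{lem}\label{lem:ball}
Let $P$ be stationary with intensity $m<\infty$ and $\W(P)<\infty$. Then $\E_P[n_r^2]<\infty$ for all $r$, the signed measure $\kappa:=g\,\alpha-m^2w\,dv$ has finite variation on bounded sets, and
\[
\lim_{R\to\infty}\int\psi_R\,d\kappa=\W(P),\qquad\text{where }\psi_R:=\phi_R/|B_R| .
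\]
\end{lem}
\begin{proof}
The integrand of \eqref{W} is finite for a.e.\ $r$, which gives the first claim. Since $\psi_R\uparrow1$, the case $s>d$ follows by monotone convergence. Let $s\le d$.

\emph{Step 1: small scales.} Write $g=g_0+g_1$, where $g_1:=\int_1^\infty\phi_r\,\omega(dr)$ is bounded. Let $\gamma:=\alpha+m\delta_0-m^2dv$ be the covariance measure, which is locally finite. Then
\[
\kappa=\kappa_0+g_1\gamma-mg_1(0)\delta_0,\qquad\kappa_0:=g_0\,\alpha-\1_{s<d}\,m^2g_0\,dv .
\]
The kernel $g_0$ is integrable if $s<d$. As $\W(P)<\infty$, it follows that $\kappa_0$ is a finite signed measure, whose mass is the part $r<1$ of \eqref{W}. Hence $\int\psi_R\,d\kappa_0$ tends to this mass. Since $mg_1(0)=\int_1^\infty\E_P[n_r]\,\omega(dr)$, it remains to show that
\begin{equation}\label{goal}
\int\psi_R\,g_1\,d\gamma\longrightarrow\int_1^\infty\Var_P[n_r]\,\omega(dr).
\end{equation}
The right-hand side is finite by assumption.

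\emph{Step 2: spectral representation.} Let $\hat\varphi(k):=\int\varphi(y)e^{-2\pi ik\cdot y}dy$. The Bartlett spectrum of $P$ is a positive measure $\Sigma$ such that
\begin{equation}\label{Bart}
\Var_P[\cC(\varphi)]=\iint\varphi(y)\varphi(y+v)\,dy\,\gamma(dv)=\int|\hat\varphi|^2\,d\Sigma,\qquad\sup_k\Sigma(B(k,1))<\infty ,
\end{equation}
see \cite[Section 8.2]{DVJ}. By mollification, the identity extends from smooth $\varphi$ to real bounded Borel $\varphi$ with compact support.

Let $\Phi:=|\widehat{\1_{B_1}}|^2/|B_1|$. This is a continuous probability density with $\Phi(0)>0$, and the decay of Bessel functions gives $\Phi(k)\le C(1+|k|)^{-d-1}$. We have $\hat\psi_R=\Phi_R:=R^d\Phi(R\,\cdot)$. Define
\[
\hat g_1(k):=\int_1^\infty\hat\phi_r(k)\,\omega(dr)=c_{s,d}|B_1|\int_1^\infty\Phi(rk)\,r^{d-s-1}dr .
\]
The right-hand side of \eqref{goal} is $\int\hat g_1\,d\Sigma$. Now apply \eqref{Bart} to $\varphi=\1_{B_R\cap B(z,r)}$ and integrate over $z$. This yields $\int\phi_R\phi_r\,d\gamma=\int\hat\phi_R*\hat\phi_r\,d\Sigma$. Integrating over $r$, we see that the left-hand side of \eqref{goal} is $\int\Phi_R*\hat g_1\,d\Sigma$.

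\emph{Step 3: domination.} Let $\Theta(k):=|k|^{-d-1}$ for $|k|>1$. For $|k|\le1$ let $\Theta(k):=|k|^{s-d}$ if $s<d$, and $\Theta(k):=\log(e/|k|)$ if $s=d$. This function is integrable, radially decreasing, and satisfies $\Theta(k/2)\le C\Theta(k)$. The formula for $\hat g_1$ shows that $\hat g_1$ is continuous away from $0$, that $\hat g_1\le C\Theta$ everywhere, and that $\hat g_1\ge c\Theta$ near $0$, with $\hat g_1(0)=\infty$. From $\int\hat g_1\,d\Sigma<\infty$ and \eqref{Bart} we deduce
\[
\int\Theta\,d\Sigma<\infty,\qquad\Sigma(\{0\})=0 .
\]
For $R\ge1$ we have $\Phi_R(k)\le C\min(|k|^{-d},|k|^{-d-1})$. Splitting $\int\Phi_R(k-\tilde k)\Theta(\tilde k)\,d\tilde k$ at $|\tilde k|=|k|/2$ gives
\[
\Phi_R*\Theta(k)\le\Theta(k/2)+C\min(|k|^{-d},|k|^{-d-1})\int_{B_{|k|/2}}\Theta\le C\,\Theta(k).
\]
Finally $\Phi_R*\hat g_1\to\hat g_1$ pointwise away from $0$. Dominated convergence proves \eqref{goal}.
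\end{proof}

\subsection{Derivation of the infinite-volume limit}
Multiplying $\lambda$ by a constant shifts $\bS$, $\frac1N\Ent(\cdot|\lambda^{\otimes N})$ and $-\frac1N\log\mathbb L_N(\cdot)$ by the same amount. Until the end of Section \ref{sec:LB} we may therefore assume $\int\lambda=1$.

\begin{prop}\label{prop:liminf}
For $N$ in an infinite set of integers, let $Q_N$ be a probability measure on $\Omega^N$, and suppose that $\E_{Q_N}[\Emp]\to\bP$ in $\bM$. Assume that $\E_{Q_N}[G_N]=O(N)$ and, if $s>d$, that $\Ent(Q_N|\lambda^{\otimes N})=O(N)$. Then $\bP$ is admissible, and
\[
\liminf\frac1N\E_{Q_N}[G_N]\ge\bW(\bP),\qquad\liminf\frac1N\Ent(Q_N|\lambda^{\otimes N})\ge\bS(\bP).
\]
\end{prop}
\begin{proof}
We have $\E_{Q_N}[\Emp]=dx\otimes Q_N^x$, where $Q_N^x$ is the law of $\theta_{N^{1/d}x}\XN'$.

\emph{Step 1: stationarity.} For $\chi\in C_c(\R^d)$, $F\in C_b(\cX)$ and $v\in\R^d$,
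\[
\int\chi(x)\,\E_{Q_N^x}[F\circ\theta_v]\,dx=\int\chi(x-N^{-1/d}v)\,\E_{Q_N^x}[F]\,dx .
\]
Passing to the limit for countably many $\chi,F,v$ shows that $P^x$ is stationary for a.e.\ $x$. Its intensity $\rho(x)$ satisfies $\int\rho\le1$, because $\bP\in\bM$. Such a process has almost surely no point on a given sphere, so $n_r$ is continuous $\bP$-a.e. Hence, for all $r>0$ and all integers $n$,
\begin{equation}\label{weak}
Q_N^x(n_r=n)\rightharpoonup P^x(n_r=n)\quad\text{weakly-$*$ in }L^\infty(dx).
\end{equation}

\emph{Step 2: the density when $s\ge d$.} By \eqref{coer}, $\E_{Q_N}\|\xi_N\|_2^2=O(1)$. In particular $\int\E_{Q_N^x}[n_{1/2}\1_{n_{1/2}>T}]\,dx=O(1/T)$, uniformly in $N$. With \eqref{weak}, this shows that $\E_{Q_N}[\xi_N]\rightharpoonup\rho$ weakly in $L^2$. If $s=d$, then \eqref{linear} and Lemma \ref{lem:h} give
\begin{equation}\label{Delta}
\frac1N\E_{Q_N}[\Delta_N]\longrightarrow2\int h\,(\rho-\mu).
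\end{equation}
If $s>d$, let $\rho_N$ be the average of the one-particle marginals of $Q_N$. Superadditivity and convexity give $\Ent(\rho_N|\lambda)=O(1)$, so $(\rho_N)$ is tight by \eqref{E2}. Since $\int_{B_{L+1}}\E_{Q_N}[\xi_N]\ge\rho_N(B_L)$ for all $L$, we get $\int\rho=1$.

\emph{Step 3: the energy.} By \eqref{GN} and \eqref{Delta}, $\frac1N\E_{Q_N}[\cE(\XN',\mu')]$ is bounded above. Let $\underline D(r):=\liminf\frac1N\E_{Q_N}[D_r(\XN',\mu')]$. By \eqref{scales}, Lemma \ref{lem:stab} and Fatou's lemma,
\begin{equation}\label{Fatou}
\int\underline D\,d\omega\le\liminf\frac1N\E_{Q_N}[\cE(\XN',\mu')]<\infty .
\end{equation}
For $r\le r_0$, \eqref{weak} gives $\underline D(r)\ge\int\E_{P^x}[n_r(n_r-1)]\,dx$. For $r>r_0$,
\[
\frac1N\E_{Q_N}[D_r]=\int\sum_{n\ge0}\big(n-a_N(x)\big)^2\,Q_N^x(n_r=n)\,dx-|B_r|,
\]
where $a_N(x):=\mu'(B(N^{1/d}x,r))$ tends to $\mu(x)|B_r|$ at every Lebesgue point of $\mu$. Restrict to $|x|\le T$ and $n\le T$, and truncate the square at height $T$. Using \eqref{weak} and then letting $T\to\infty$, we obtain
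\[
\underline D(r)\ge\int\E_{P^x}\big[(n_r-\mu(x)|B_r|)^2\big]dx-|B_r|\ge|B_r|^2\int(\rho-\mu)^2-|B_r| .
\]
If $s\le d$, then $\int_1^\infty|B_r|^2\omega(dr)=\infty$, so \eqref{Fatou} forces $\rho=\mu$. Thus $\bP$ is admissible in all cases, and the limit in \eqref{Delta} is zero. Moreover, for every $r$, $\underline D(r)$ is at least the integral over $x$ of the integrand of \eqref{W} for $P^x$. Fubini's theorem applies by \eqref{neg}, and gives $\int\underline D\,d\omega\ge\bW(\bP)$. This proves the first inequality.

\emph{Step 4: the entropy.} Let $Q_N'$ be the law of $\XN'$. The process $\Poi^{\lambda'}$ has exactly $N$ points with probability at least $cN^{-1/2}$, and they are then independent with density $\lambda'/N$. Hence
\[
\Ent(Q_N'|\Poi^{\lambda'})\le\Ent(Q_N|\lambda^{\otimes N})+O(\log N).
\]
Let $\Poi_N^x$ be the Poisson process of intensity $\lambda(x+N^{-1/d}\cdot)$. Apply superadditivity to a grid of cubes of side $R$, and average over the translates of the grid. This gives
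\[
\frac1N\Ent(Q_N'|\Poi^{\lambda'})\ge R^{-d}\int\Ent\big((Q_N^x)_{K_R}\,\big|\,(\Poi_N^x)_{K_R}\big)\,dx .
\]
The average of the integrand over $x\in B_L$ is the relative entropy of two joint laws of a uniform tag in $B_L$ and a configuration in the open cube $K_R$. Both laws converge weakly. For the first this is the hypothesis. For the second, $(\Poi_N^x)_{K_R}\to\Poi^{\lambda(x)}_{K_R}$ in total variation at every Lebesgue point of $\lambda$. By joint lower semi-continuity,
\[
\liminf\frac1N\Ent(Q_N|\lambda^{\otimes N})\ge\int_{B_L}R^{-d}\,\Ent\big(P^x_{K_R}\,\big|\,\Poi^{\lambda(x)}_{K_R}\big)\,dx .
\]
Let $L\to\infty$ and then $R\to\infty$. By Fatou's lemma, the left-hand side is at least $\int\ent[P^x|\Poi^{\lambda(x)}]\,dx$. This equals $\bS(\bP)$ by \eqref{entscale}.
\end{proof}

\section{Proof of the large deviation principle}
We write $\mathcal A_N(\bP,\eps):=\{\XN\in\Omega^N:\Emp(\XN)\in B(\bP,\eps)\}$.

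\subsection{The LDP upper bound}
\begin{prop}\label{prop:UB}
For every $\bP\in\bM$,
\[
\lim_{\eps\to0}\limsup_{N\to\infty}\frac1N\log\mathbb L_N(\mathcal A_N(\bP,\eps))\le-\bF(\bP).
\]
\end{prop}
\begin{proof}
Call the left-hand side $-a$. We may assume $a<\infty$, and $a>-\infty$ by \eqref{coer}. Along a subsequence there are $\eps_N\to0$ such that $\frac1N\log\mathbb L_N(\mathcal A_N(\bP,\eps_N))\to-a$. Let $Q_N$ be the normalized restriction of $\mathbb L_N$ to $\mathcal A_N(\bP,\eps_N)$. Then
\[
\beta\,\E_{Q_N}[G_N]+\Ent(Q_N|\lambda^{\otimes N})=-\log\mathbb L_N(\mathcal A_N(\bP,\eps_N))=aN+o(N).
\]
Both terms on the left are at least $-CN$, so both are $O(N)$. As balls are convex, $\E_{Q_N}[\Emp]\to\bP$. Proposition \ref{prop:liminf} gives $a\ge\bF(\bP)$.
\end{proof}

\subsection{The LDP lower bound}\label{sec:LB}
\begin{prop}\label{prop:LB}
For every $\bP\in\bM$ and $\eps>0$,
\[
\liminf_{N\to\infty}\frac1N\log\mathbb L_N(\mathcal A_N(\bP,\eps))\ge-\bF(\bP).
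\]
\end{prop}

This will follow from the next construction.

\begin{prop}\label{prop:rec}
Let $\bP$ be admissible, with $\bW(\bP)<\infty$ and with intensity $\rho$ vanishing outside $\Omega$. There are probability measures $Q_N$ on $\Omega^N$, whose one-particle marginals are absolutely continuous with respect to $\rho$, such that $\E_{Q_N}[d_{\bM}(\Emp,\bP)]\to0$ and
\[
\limsup\frac1N\E_{Q_N}[G_N]\le\bW(\bP),\qquad\limsup\frac1N\Ent(Q_N|\lambda^{\otimes N})\le\bS(\bP).
\]
\end{prop}
\begin{proof}
If $\bS(\bP)=\infty$, all statements on entropy below are to be omitted. If $s\le d$ we take $\rho=\mu$ everywhere. The construction has two parameters, $\delta\in(0,\frac1{10})$ and $R\ge1$. We write $\err$ for any quantity such that
\[
\lim_{\delta\to0}\limsup_{R\to\infty}\limsup_{N\to\infty}|\err|=0 .
\]
The notation $o(N)$ refers to fixed $\delta$ and $R$. Constants may depend on $\bP$, and depend on $\delta$ or $R$ only when indicated. By a diagonal argument, it is enough to prove the three assertions up to $\err$.

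\medskip
\textbf{Step 1.} \emph{Reduction to finitely many processes.}
Let $\vartheta:=(1-\delta)^{-4}\le2$ and $\tilde P^x:=\Dil_\vartheta P^x$. This compression leaves room for thinning. Consider the finitely many functionals
\[
\Psi\in\{\W,\ \ent\}\cup\{P\mapsto\E_P[F_l]:\ l\le1/\delta\}.
\]
Discard the null set of $x$ where $P^x$ is not stationary of intensity $\rho(x)$, or some $\Psi(\tilde P^x)$ is infinite, or (if $s=d$) $\mu$ is discontinuous. Split the rest of $\{\rho>0\}$ into countably many Borel sets on which $\log\rho$ varies by less than $|\log(1-\delta)|$. On each of these, $\rho$ has a positive infimum. Split them again so that each $\Psi(\tilde P^x)$ varies by less than $\delta$ times this infimum.

Choose non-empty compact subsets $A_j$ of finitely many of the resulting sets, so that $A:=\bigcup_jA_j$ satisfies $\int_A\rho\ge1-\delta$. Let $P_j$ be the value of $\tilde P^x$ at one point of $A_j$, and let $m_j$ be its intensity. For $x\in A_j$,
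\begin{equation}\label{disc}
(1-\delta)^5m_j<\rho(x)<(1-\delta)^3m_j,\qquad|\Psi(P_j)-\Psi(\tilde P^x)|\le\delta\rho(x).
\end{equation}
The functions $\W(P^x)$ and $\ent(P^x)$ are integrable and vanish where $\rho=0$. Their integrals over $A^c$ therefore tend to $0$ with $\delta$. By \eqref{entscale}, \eqref{Wscale} and \eqref{disc},
\begin{equation}\label{sums}
\begin{gathered}
\sum_j|A_j|\,\W(P_j)=\bW(\bP)+\err,\qquad\sum_j|A_j|\,\ent(P_j)=\int\ent(P^x)\,dx+\err,\\
\sum_j|A_j|\big(|\W(P_j)|+m_j\big)\le C .
\end{gathered}
\end{equation}

\textbf{Step 2.} \emph{Generating configurations.}
By Vitali's covering theorem, there are finitely many balls with disjoint closures contained in $K_1$ and total volume $\mathsf v\ge1-\delta$. Dilate them by $R$ and repeat them in every cell $K_R+z$, $z\in R\Z^d$. The radii and the mutual distances of the balls so obtained are at least $c_\delta R$.

Let $\mathcal B_j$ be the family of those balls that meet $A_j'$, and let $O_j$ be their union. For large $N$ the families $\mathcal B_j$ are disjoint. Since $A_j$ is compact, the cells meeting $A_j'$ have total volume $N|A_j|+o(N)$. Since rapidly oscillating periodic functions converge weakly-$*$ to their mean, we get
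\begin{equation}\label{geom}
|O_j\setminus A_j'|=o(N),\qquad|O_j|=\mathsf vN|A_j|+o(N),\qquad\int_{O_j\cap A_j'}\rho'=\mathsf vN\int_{A_j}\rho+o(N).
\end{equation}
Let
\[
U:=\bigcup_j\{y\in O_j:\rho'(y)<(1-\delta)^3m_j\}.
\]
This set contains each $O_j\cap A_j'$, so $\int_U\rho'\ge(1-\delta)^2N-o(N)$. If $s=d$, then $U=\bigcup_jO_j$ for large $N$, because $\mu$ is continuous at every point of the compact set $A_j$.

Define the target intensity by
\[
b:=\sigma\rho'\ \text{ if }s\le d,\qquad b:=\sigma\rho'\1_U\ \text{ if }s>d,\qquad\text{with $\sigma$ such that }\int b=N+N^{2/3}.
\]
For large $N$ we have $1\le\sigma\le(1-\delta)^{-3}$. On $O_j$ put $p:=b\1_U/m_j$, and put $f:=b\1_{U^c}$. By \eqref{disc}, for large $N$,
\begin{equation}\label{p}
0\le p\le1,\qquad p\ge(1-\delta)^5\ \text{ on }O_j\cap A_j',\qquad\int f\le3\delta N .
\end{equation}
We now sample the following pieces independently.
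\begin{itemize}
\item For each $j$ and $B\in\mathcal B_j$, let $\cC_B^*$ be a sample of $P_j$ restricted to $B$. Keep each of its points $y$ independently with probability $p(y)$, and call the result $\cC_B$.
\item Let $\cC_0$ be a process of intensity $f$. It is Poisson if $s<d$. It is given by Lemma \ref{lem:hc} with $m_0=2\sup\mu$ if $s=d$. It is empty if $s>d$, where $f=0$.
\end{itemize}
Then $\cC:=\cC_0+\sum_B\cC_B$ has intensity exactly $b$. By independence and Lemmas \ref{lem:hc} and \ref{lem:ball}, every bounded $\varphi$ satisfies
\begin{equation}\label{var}
\Var[\cC(\varphi)]\le C_{\delta,R}\,N\|\varphi\|_\infty^2 .
\end{equation}

\textbf{Step 3.} \emph{Energy estimate.}
Let $Y:=\cE(\cC,\sigma\mu')$. Either $b=\sigma\mu'$ or $w=0$, so
\[
\E[Y]=\E\sum_{y\ne z\in\cC}g(y-z)-\iint w(y-z)b(y)b(z)\,dy\,dz .
\]
We split both terms according to the pieces to which $y$ and $z$ belong.

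\emph{Distinct pieces.} By independence, these contribute the integral of $(g-w)(y-z)b(y)b(z)$ over the corresponding pairs. If $s<d$ this is zero. If $s>d$ it is at most $C_\delta NR^{d-s}$, since $b\le\max_jm_j$ and the balls are $c_\delta R$ apart. If $s=d$, one of $y,z$ lies in a ball $B$ and the other lies outside $B$. As $\int|v|(g-w)(v)\,dv<\infty$, the contribution is then at most
\[
2m_0^2\sum_B\int(g-w)(v)\,|B\setminus(B+v)|\,dv\le C\sum_B|B|^{1-1/d}\le C_\delta N/R .
\]

\emph{The piece $\cC_0$.} Its contribution is zero unless $s=d$. In that case it is the integral of $g(y-z)\rho^{(2)}(y,z)-w(y-z)f(y)f(z)$. This function is at most $Cf(y)$ and vanishes for $|y-z|>2\max(1,r_*)$. The contribution is thus at most $C\delta N$.

\emph{A ball $B\in\mathcal B_j$.} Let $\kappa_j$ be the measure associated with $P_j$ in Lemma \ref{lem:ball}. The contribution of $B$ is
\begin{equation}\label{oneball}
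\int\kappa_j(dv)\int(p\1_B)(y)\,(p\1_B)(y+v)\,dy .
\end{equation}
Replacing $p$ by its mean $p_B$ on $B$ changes this by at most $2|\kappa_j|(B_R)\int_B|p-p_B|$. On $O_j$ we have $p=\sigma u_j'$, where $u_j:=m_j^{-1}\rho\,\1_{\{\rho<(1-\delta)^3m_j\}}$ is an integrable function independent of $N$. By continuity of translations in $L^1$,
\[
\sum_{B\in\mathcal B_j}\int_B|p-p_B|\le C_{\delta,R}\,N\int_{B_R}\|u_j(\cdot+N^{-1/d}v)-u_j\|_1\,dv=o(N).
\]
After the replacement, \eqref{oneball} equals $p_B^2|B|\int\psi_r\,d\kappa_j$, where $r\ge c_\delta R$ is the radius of $B$. By Lemma \ref{lem:ball}, the last integral tends to $\W(P_j)$ as $R\to\infty$. From $2p_B-1\le p_B^2\le1$, \eqref{geom} and \eqref{p}, we get
\[
(1-C\delta)N|A_j|-o(N)\le\sum_{B\in\mathcal B_j}p_B^2|B|\le N|A_j|+o(N).
\]
Adding all contributions and using \eqref{sums}, we conclude that
\begin{equation}\label{EY}
\E[Y]\le N\big(\bW(\bP)+\err\big).
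\end{equation}

\textbf{Step 4.} \emph{Fixing the number of points.}
Let $M:=|\cC|$ and $\Gamma:=\{N\le M\le N+2N^{2/3}\}$. By \eqref{var}, $\Prob(\Gamma)\to1$. On $\Gamma$, draw $y_1,\dots,y_N$ from $\cC$ uniformly without replacement, and set $x_i:=N^{-1/d}y_i$. We define $Q_N$ as the law of $\XN$ given $\Gamma$.

Since $\XN'\le\cC$, the one-particle marginal $\rho_N$ of $Q_N$ satisfies $\rho_N\le\sigma\rho/\Prob(\Gamma)\le\vartheta\rho$ for large $N$. In particular $Q_N$ is carried by $\Omega^N$. Also $|\rho_N-\rho|\le\rho$ and $\int|\rho_N-\rho|\le2(\vartheta-1)$. Therefore
\begin{equation}\label{marg}
\int\varphi\,\rho_N=\int\varphi\,\rho+\err\qquad\text{for each fixed }\varphi\in L^1(\rho\,dx).
\end{equation}

On $\Gamma$ let $t:=N/M$. Given $\cC$, each point is drawn with probability $t$, and each pair with probability at most $t^2$. Since $g\ge0$,
\[
\E\big[\cE(\XN',\mu')\,\big|\,\cC\big]\le t^2\,\cE\big(\cC,\tfrac MN\mu'\big)\quad\text{on }\Gamma .
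\]
If $s>d$ the last factor is $Y$. If $s\le d$, then $M/N=\sigma+\eta$ with $\eta:=(M-\E M)/N$. Setting $\varphi:=w*\mu'$, we have
\[
\cE\big(\cC,\tfrac MN\mu'\big)=Y-2\eta\big(\cC(\varphi)-\E[\cC(\varphi)]\big)+\eta^2\int\varphi\,\mu' .
\]
By \eqref{var}, the last two terms have $L^1$ norm at most $C_{\delta,R}\|\varphi\|_\infty$. This is $o(N)$, since $\|\varphi\|_\infty$ is $O(N^{1-s/d})$ for $s<d$ and $O(\log N)$ for $s=d$. Next, Lemma \ref{lem:stab} gives
\[
\E[t^2\1_\Gamma Y]\le\E[Y]+C\,\E\big[(1-t^2\1_\Gamma)(N+M)\big]=\E[Y]+o(N),
\]
because $1-t^2\1_\Gamma\in[0,1]$ tends to $0$ in probability and $M/N$ is bounded in $L^2$. With \eqref{EY} we obtain $\E_{Q_N}[\cE(\XN',\mu')]\le N(\bW(\bP)+\err)$.

The term with $\zeta$ in \eqref{GN} vanishes $Q_N$-a.s. If $s=d$, then $\frac1N\E_{Q_N}[\Delta_N]=2\int h_N(\rho_N-\mu)=\err$, by Lemma \ref{lem:h} and \eqref{marg}. This proves the bound on $\E_{Q_N}[G_N]$.

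\medskip
\textbf{Step 5.} \emph{Entropy estimate.}
If every $P_j$ were replaced by $\Poi^{m_j}$, and the law of $\cC_0$ by $\Poi^f$, then Step 2 would produce $\Poi^b$. By data processing, additivity and Lemma \ref{lem:hc},
\[
\Ent(\mathrm{Law}(\cC)|\Poi^b)\le\sum_j\sum_{B\in\mathcal B_j}\Ent\big((P_j)_B\,\big|\,\Poi^{m_j}_B\big)+2\int f .
\]
By superadditivity and \eqref{ent}, the balls of $\mathcal B_j$ lying in one cell contribute at most $R^d\,\ent(P_j)$. So the right-hand side is at most $N\sum_j|A_j|\,\ent(P_j)+6\delta N+o(N)$.

Applied to $\Poi^b$, the conditioning and drawing of Step 4 produce $N$ independent points, with density $\tilde\rho(x):=b(N^{1/d}x)/(1+N^{-1/3})$. By data processing, \eqref{E1} and \eqref{sums},
\[
\Ent(Q_N|\tilde\rho^{\otimes N})\le\frac{\Ent(\mathrm{Law}(\cC)|\Poi^b)}{\Prob(\Gamma)}\le N\Big(\int\ent(P^x)\,dx+\err\Big).
\]
We have $\tilde\rho\le\vartheta\rho$, and $\log(\rho/\lambda)\in L^1(\rho\,dx)$ since $\bS(\bP)<\infty$. Hence, by \eqref{marg},
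\[
\frac1N\Ent(Q_N|\lambda^{\otimes N})\le\frac1N\Ent(Q_N|\tilde\rho^{\otimes N})+\log\vartheta+\int\rho_N\log\frac\rho\lambda\le\bS(\bP)+\err .
\]

\textbf{Step 6.} \emph{Convergence of the empirical process.}
Fix $l$, and choose $L$ so that $F_l$ depends only on the points in $B_L$. For a configuration $\mathcal D$ set
\[
T(\mathcal D):=\int\chi_l(x)\,F_l(\theta_{N^{1/d}x}\mathcal D)\,dx ,
\]
so that $T(\XN')=T_l(\Emp(\XN))$. It suffices to show that $\E_{Q_N}|T(\XN')-T_l(\bP)|=\err$.

Adding or removing one point changes $T$ by at most $C_l/N$. One passes from $\cC^*:=\sum_B\cC_B^*$ to $\XN'$ by thinning, adding $\cC_0$, and deleting at most $2N^{2/3}$ points. By \eqref{sums}, \eqref{geom} and \eqref{p}, this affects at most $C\delta N+o(N)$ points on average. Moreover $\Var[T(\cC^*)]\to0$, since $F_l(\theta_y\cC^*)$ and $F_l(\theta_z\cC^*)$ are independent when $|y-z|>R+2L$. As $T$ is bounded and $\Prob(\Gamma)\to1$, it remains to prove that $\E[T(\cC^*)]=T_l(\bP)+\err$.

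If $x\notin A$, then $F_l(\theta_{N^{1/d}x}\cC^*)=1$ for large $N$, because $A$ is compact. On the other hand,
\[
\int_{A^c}\big|\E_{P^x}[F_l]-1\big|\,dx\le|B_L|\int_{A^c}\rho\le|B_L|\,\delta .
\]
If $x\in A_j$ and $B(N^{1/d}x,L)$ is contained in a ball of the packing, then $\E[F_l(\theta_{N^{1/d}x}\cC^*)]=\E_{P_j}[F_l]$. By periodicity, the set of $x\in\mathrm{supp}\,\chi_l$ for which this containment fails has measure $\err$. By \eqref{disc}, replacing $\E_{P_j}[F_l]$ by $\E_{\tilde P^x}[F_l]$ costs at most $C_l\delta$ in total. Finally, $\E_{\tilde P^x}[F_l]\to\E_{P^x}[F_l]$ boundedly as $\delta\to0$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:LB}]
We may assume $\bF(\bP)<\infty$, so that Proposition \ref{prop:rec} applies. Let $L_N:=\mathbb L_N(\Omega^N)$. By \eqref{LN},
\[
0\le\Ent(Q_N|\PN)=\beta\,\E_{Q_N}[G_N]+\Ent(Q_N|\lambda^{\otimes N})+\log L_N\le N\bF(\bP)+\log L_N+o(N).
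\]
Together with \eqref{coer}, this shows that $\log L_N=O(N)$. Since $Q_N(\mathcal A_N(\bP,\eps))\to1$, inequality \eqref{E2} gives
\[
-\log\PN(\mathcal A_N(\bP,\eps))\le N\bF(\bP)+\log L_N+o(N).
\]
As $\mathbb L_N=L_N\PN$, this is the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm} and Corollary \ref{cor}}
By Propositions \ref{prop:UB} and \ref{prop:LB}, for every $\bP\in\bM$,
\[
-\bF(\bP)=\inf_{\eps>0}\limsup_{N\to\infty}\frac1N\log\mathbb L_N(\mathcal A_N(\bP,\eps))=\inf_{\eps>0}\liminf_{N\to\infty}\frac1N\log\mathbb L_N(\mathcal A_N(\bP,\eps)).
\]
This formula shows that $\bF$ is lower semi-continuous. Its sublevel sets are therefore compact, and its minimum is attained. The minimum is finite by Section \ref{sec:rate}. The lower bound for open sets is immediate. The upper bound for a closed set follows by covering it with finitely many small balls, since $\bM$ is compact. Applying both bounds to $\bM$ itself gives
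\begin{equation}\label{logZ}
\log\ZN+\beta\Lambda_N=\log\mathbb L_N(\Omega^N)=-N\min\bF+o(N).
\end{equation}
Dividing $\mathbb L_N$ by its mass proves Theorem \ref{thm}.

For the corollary, fix the intensity $\rho$. By \eqref{entscale} and \eqref{Wscale}, the infimum of $\beta\,\W(P)+\ent(P)$ over stationary $P$ of intensity $m>0$ is
\[
m\,\mathsf f(\beta m^{s/d})+\1_{s=d}\,\beta|B_1|m^2\log m .
\]
Since subsets of $\R^2$ are separable, the infimum defining $\mathsf f(t)$ can be restricted to one sequence of processes, independent of $t$. For each $x$, take the first of them that achieves $\mathsf f(\beta\rho(x)^{s/d})$ within $\eps$, and dilate it to intensity $\rho(x)$. This choice is measurable, and it misses the integral of the pointwise infimum by at most $\eps$. Hence $\bF$ can be minimized under the integral sign. The corollary now follows from \eqref{logZ}, using $\int h_N\mu\to\int h\mu$ when $s=d$. \qed

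\section{Additional proof: Proposition \ref{prop:min}}
Let $s\le d$, and let $\mathsf w$ be the infimum of $\bW$ over admissible elements. By \eqref{Wscale},
\[
\mathsf w=C_{s,d}\int\mu^{1+s/d}+\1_{s=d}\,|B_1|\int\mu^2\log\mu ,
\]
and this is the integral over $x$ of the infimum of $\W$ at intensity $\mu(x)$.

Let $\bP$ be admissible with finite energy. Under the measures $Q_N$ of Proposition \ref{prop:rec}, the last term of \eqref{split} vanishes almost surely. Taking expectations, and then the infimum over $\bP$, we get
\[
\limsup_{N\to\infty}\frac1N\Big(N^{-s/d}\inf\HN-\Lambda_N\Big)\le\mathsf w .
\]

Conversely, let $\HN(\XN)\le\inf\HN+o(N^{1+s/d})$. By \eqref{split} and $\zeta\ge0$,
\[
G_N(\XN)\le N^{-s/d}\inf\HN-\Lambda_N+o(N)\le N\mathsf w+o(N).
\]
Take any subsequence along which $\Emp(\XN)$ converges, say to $\bP$. Proposition \ref{prop:liminf}, with $Q_N=\delta_{\XN}$, shows that $\bP$ is admissible and that $\liminf G_N(\XN)/N\ge\bW(\bP)\ge\mathsf w$ along this subsequence. Hence $\bW(\bP)=\mathsf w$, so $P^x$ is a minimizer for a.e.\ $x$. By compactness of $\bM$,
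\[
N^{-s/d}\inf\HN=\Lambda_N+N\mathsf w+o(N),
\]
which is the stated expansion. \qed

\end{document}
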